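\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,bm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\P{{\mathcal P}}
\def\W{{\mathcal W}}
\def\K{{\mathcal K}}
\def\J{{\mathcal J}}
\def\D{{\mathcal D}}
\def\M{{\mathcal M}}
\def\NN{{\mathcal N}}
\def\Sol{{\mathcal S}}
\def\Res{{\mathcal R}}
\def\dd{{\mathsf d}}
\def\TV{{\mathrm{TV}}}
\def\tr{{\mathrm{Tr}}}
\def\Var{{\mathrm{Var}}}
\def\Cov{{\mathrm{Cov}}}

\title[Mean field approximations without convexity]{Mean field approximations without convexity: Mixtures of solutions and sharp error bounds}
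\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How accurate is the mean field approximation of a Gibbs measure in $n$ variables when the interactions are weak but the potential is otherwise arbitrary? We measure the interactions by the sum $\K$ of the squared mixed second differences of the potential, and we assume neither concavity nor low complexity of the gradient. First, we show that the Gibbs measure is within entropy $O(\K)$ of an explicit mixture of product measures, which solve the mean field equations up to an error of the same order. Second, we show that the partition function equals, up to a factor $e^{O(1+\K)}$, the \emph{sum} of the variational lower bounds over a net of these approximate solutions. This gives a necessary and sufficient condition for the validity of the mean field approximation, which can fail at leading order even when $\K$ is bounded. By counting solutions we obtain the optimal error $\K\log(n/\K)$ for bounded pair interactions at any temperature. For exponential random graphs on $N$ vertices we reduce the error from $N^{3/2}$ to $N\log N$, which is optimal up to the logarithm. Finally, we deduce that the projected log-Sobolev inequality, which governs the independent projection of the Langevin diffusion, also governs the diffusion itself up to an error $O(\K)$.
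\end{abstract}

\maketitle

\section{Introduction}

Fix Polish spaces $E_1,\ldots,E_n$ and a product probability measure $\lambda=\lambda^1\otimes\cdots\otimes\lambda^n$ on $E=E_1\times\cdots\times E_n$. A potential $f$ on $E$ defines the Gibbs measure
\begin{equation}\label{def:Gibbs}
\rho_*(d\bm{x})=\frac1Z e^{f(\bm{x})}\lambda(d\bm{x}).
\end{equation}
Write $H$ for relative entropy and $\P^{\otimes n}$ for the set of product probability measures on $E$. Each $\mu\in\P^{\otimes n}$ provides a lower bound on $\log Z$, namely
\[
\Phi(\mu):=\int f\,d\mu-H(\mu\,|\,\lambda)=\log Z-H(\mu\,|\,\rho_*).
\]
The \emph{mean field approximation}, or mean field variational inference, selects the best of these bounds. Its error is
\begin{equation}\label{def:gap}
\Delta:=\log Z-\sup_{\mu\in\P^{\otimes n}}\Phi(\mu)=\inf_{\mu\in\P^{\otimes n}}H(\mu\,|\,\rho_*).
\end{equation}
Let $\bm{x}^{-i}$ denote $\bm{x}$ without its $i$th coordinate. An optimizer satisfies the \emph{mean field equations} $\mu=\Gamma\mu$, where $\Gamma\mu$ is the product measure with factors
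\begin{equation}\label{def:Gamma}
\Gamma^i\mu(dy)\ \propto\ \exp\Big(\int f(y,\bm{x}^{-i})\,\mu(d\bm{x})\Big)\lambda^i(dy).
\end{equation}
When $E_i=\R^d$, the solutions are the stationary laws of the \emph{independent projection} of Lacker \cite{Lacker},
\[
dX^i_t=\E[\nabla_i\log\rho_*(\bm{X}_t)\,|\,X^i_t]\,dt+\sqrt2\,dB^i_t,\qquad i=1,\ldots,n,
\]
which is the gradient flow for \eqref{def:gap}.

Two general hypotheses are known to make $\Delta$ small. The first is strong log-concavity of $\rho_*$. It bounds $\Delta$ by the expected squared Frobenius norm of the off-diagonal part of $\nabla^2f$ \cite{LMY}, and a similar quantity bounds the distance between the Langevin diffusion and its independent projection at all times \cite[Section 2.6]{Lacker}. These bounds are sharp, but they exclude phase transitions. The second hypothesis, from the theory of nonlinear large deviations \cite{CD,Eldan18,Austin19}, is that the set of all gradients of $f$ has low complexity. It allows phase transitions, but it is a global condition, and the resulting bounds are typically larger by a power of $n$.

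This paper determines what a small Hessian implies when neither hypothesis is made. For $i\ne j$ let
\[
a_{ij}:=\sup\big|f(\bm{x})-f(\bm{x}^{i\to y})-f(\bm{x}^{j\to z})+f(\bm{x}^{i\to y,\,j\to z})\big|,
\]
where the superscripts indicate replacement of coordinates and the supremum is over $\bm{x},y,z$. Set $a_{ii}=0$ and
\begin{equation}\label{def:K}
\K:=\sum_{i,j=1}^n a_{ij}^2.
\end{equation}

\begin{example}\label{ex:pair}
Let the spaces $(E_i,\lambda^i)$ be identical, and let
\[
f(\bm{x})=\sum_{i<j}A_{ij}V(x^i,x^j).
\]
Here $V$ is a fixed bounded function, not a.e.\ of the form $u(x)+v(y)$, and $A$ is symmetric with zero diagonal and with absolute row sums bounded uniformly in $n$. Then $\K$ is a constant multiple of $\tr(A^2)$, and $\K=o(n)$ is the mean field condition of \cite{BM,LMY,Lacker}.
\end{example}

Our results come in three parts.

\subsection{Decomposition into product measures}
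For $\bm{x}\in E$, let $\mu^i_{\bm{x}}$ be the conditional law under $\rho_*$ of the $i$th coordinate given $\bm{x}^{-i}$, and set
\[
\mu_{\bm{x}}:=\mu^1_{\bm{x}}\otimes\cdots\otimes\mu^n_{\bm{x}},\qquad \pi:=\int\mu_{\bm{x}}\,\rho_*(d\bm{x}).
\]
We show that $H(\rho_*\,|\,\pi)=O(\K)$, and that a typical $\mu_{\bm{x}}$ solves the mean field equations with squared error $O(\K)$. The proof compares two ways of resampling every coordinate. Doing so simultaneously produces $\pi$, while doing so one coordinate at a time preserves $\rho_*$. The second procedure is a product of orthogonal projections, and this prevents the errors from compounding at any temperature. See Section \ref{se:decomposition}.

\subsection{The partition function as a sum over solutions}
It is not true that $\K=o(n)$ implies $\Delta=o(n)$. We give an example with $a_{ij}=O(1/n)$ and $\Delta$ of order $n$. Our main theorem states that the approximation becomes correct when the maximum over solutions is replaced by a sum:
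\begin{equation}\label{eq:intro-sum}
\log Z=\log\sum_{\mu\in\NN}e^{\Phi(\mu)}+O(1+\K),
\end{equation}
where $\NN$ is any maximal separated set of approximate solutions, at a suitable scale. Thus $\Delta$ is determined by the number of solutions at each level of $\Phi$. Solutions are far fewer than gradients, and counting them gives error bounds which are optimal, or optimal up to a logarithm, in the standard models. See Sections \ref{se:sum}--\ref{se:sharp}.

\subsection{Long-time behavior}
The decomposition extends to every measure with small entropy dissipation. Hence the Langevin diffusion is close to a mixture of approximate mean field solutions at most times, even if it takes exponentially long to mix. Under the projected log-Sobolev inequality of \cite{Lacker}, with a unique optimizer, it comes within entropy $O(\K)$ of that optimizer exponentially fast. See Section \ref{se:longtime}.

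\section{Main results}

We identify a measure on $E_i$ with its density with respect to $\lambda^i$, when it has one, and $\|\cdot\|$ denotes the norm of $L^2(\lambda^i)$. We write $\TV(p,q)=\sup_A|p(A)-q(A)|$. For $\nu\ll\lambda$, the conditional law of the $i$th coordinate given $\bm{x}^{-i}$ is $\nu_i(\cdot\,|\,\bm{x})$. On a Euclidean space, $\W_2$ is the Wasserstein distance and $I(\nu\,|\,\rho)=\int|\nabla\log(d\nu/d\rho)|^2\,d\nu$ is the relative Fisher information. We say that $\rho$ satisfies $\mathrm{LSI}(L)$ if $H(\cdot\,|\,\rho)\le\frac L2I(\cdot\,|\,\rho)$.

\subsection{Decomposition into product measures}\label{se:decomposition}

The first result needs no assumption on $f$, which may be unbounded or take the value $-\infty$. Let $\J_{ij}$ be the conditional mutual information under $\rho_*$ between coordinates $i$ and $j$ given all of the others, and let $\J=\sum_{i<j}\J_{ij}$.

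\begin{theorem}\label{th:general}
Let $\rho_*\ll\lambda$ be any probability measure. There are random vectors $\bm{X},\bm{X}',\bm{Y}$ such that $\bm{X}$ and $\bm{X}'$ have law $\rho_*$, the conditional law of $\bm{Y}$ given $\bm{X}$ is $\mu_{\bm{X}}$, and
\[
\sum_{i=1}^n\PP(X'^i\ne Y^i)^2\le4\J,\qquad
\sum_{i=1}^n\E\Big\|\sqrt{\mu^i_{\bm{X}}}-\sqrt{\mu^i_{\bm{X}'}}\Big\|^2\le8\J.
\]
\end{theorem}

By the first bound, $\rho_*$ and $\pi$ can be coupled to differ in at most $2\sqrt{n\J}$ coordinates on average. By the second, the mixture component can be approximately recovered from the sample. For a positive density, $\J=0$ forces $\rho_*$ to be a product measure. Proposition \ref{pr:counter} below shows that this implication is not stable in high dimension, and Theorem \ref{th:general} may be viewed as its stable form.

For the entropy estimates we use the following assumption.
\begin{enumerate}
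\item[(A)] The function $f$ is bounded and measurable, and it changes by at most $L$ when one coordinate is changed. The matrix $(a_{ij})$ has operator norm at most $L$.
\end{enumerate}
The constant $L$ need not be small. For bounded $f$ it suffices that $\max_i\sum_ja_{ij}\le L$: fix $\bm{o}\in E$ and move the terms $f(x^i,\bm{o}^{-i})$ from $f$ into $\lambda$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $L$, whose values may change from line to line.

Under (A), $\Gamma$ takes values in the set $\M$ of product measures whose factors have densities in $[e^{-L},e^L]$. For $\mu,\mu'\in\M$, define
\[
\dd(\mu,\mu')^2:=\sum_{i=1}^n\|\mu^i-\mu'^i\|^2,\qquad \Res(\mu):=\dd(\mu,\Gamma\mu)^2.
\]
The first quantity is comparable to $H(\mu\,|\,\mu')$. The second is the squared residual in the mean field equations. For $\nu\ll\lambda$, define also
\[
\D(\nu):=\sum_{i=1}^n\int H\big(\nu_i(\cdot\,|\,\bm{x})\,\big|\,\mu^i_{\bm{x}}\big)\,\nu(d\bm{x}),
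\]
which vanishes for $\nu=\rho_*$.

\begin{theorem}\label{th:decomposition}
Assume \emph{(A)}. For every probability measure $\nu\ll\lambda$ there is a kernel $(\nu_{\bm{x}})_{\bm{x}\in E}$ such that $\nu=\int\nu_{\bm{x}}\,\nu(d\bm{x})$ and
\[
\int\big[H(\nu_{\bm{x}}\,|\,\mu_{\bm{x}})+\Res(\mu_{\bm{x}})\big]\,\nu(d\bm{x})\le C\big(\K+\D(\nu)\big).
\]
In particular, $H(\rho_*\,|\,\pi)\le C\K$.
\end{theorem}

\begin{remark}
The last bound is local. For $S\subset\{1,\ldots,n\}$, apply it to the conditional law of $\rho_*$ given the coordinates outside $S$, and then average. By convexity of entropy, the marginals on $S$ satisfy $H(\rho_*^S\,|\,\pi^S)\le C\sum_{i,j\in S}a_{ij}^2$. If $a_{ij}=O(1/n)$, this is $O(|S|^2/n^2)$.
\end{remark}

\subsection{The partition function as a sum over solutions}\label{se:sum}

The set of approximate solutions of the mean field equations is
\[
\Sol_r:=\{\mu\in\M:\Res(\mu)\le r\}.
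\]
A subset $\NN\subset\Sol_r$ is a \emph{$\delta$-net} if every point of $\Sol_r$ is within distance $\delta$ of some point of $\NN$. It is \emph{$\delta$-separated} if its distinct points are at distance at least $\delta$. The following is our main theorem.

\begin{theorem}\label{th:sum}
Assume \emph{(A)}. There is a constant $C_0=C_0(L)\ge1$ such that the following hold for every $r\ge C_0(1+\K)$ and every countable $\NN\subset\Sol_r$.
\begin{enumerate}
\item If $\NN$ is a $\delta$-net, then $\log Z\le\log\sum_{\mu\in\NN}e^{\Phi(\mu)}+C(r+\delta^2)$. In particular,
\begin{equation}\label{eq:count}
\Delta\le\log|\NN|+C(r+\delta^2).
\end{equation}
\item If $\NN$ is $C_0\sqrt r$-separated, then $\log Z\ge\log\sum_{\mu\in\NN}e^{\Phi(\mu)}-Cr$.
\end{enumerate}
\end{theorem}

A maximal $C_0\sqrt r$-separated set is a $C_0\sqrt r$-net, and it is countable by separability. Taking $r=C_0(1+\K)$ thus gives \eqref{eq:intro-sum}, and with it a formula for the error.

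\begin{corollary}\label{co:criterion}
Assume \emph{(A)}, and let $\NN$ be as in the preceding paragraph. Let $M(t)$ be the number of $\mu\in\NN$ with $\Phi(\mu)\ge\sup_{\P^{\otimes n}}\Phi-t$. Then
\[
\Big|\Delta-\sup_{t\ge0}\big(\log M(t)-t\big)\Big|\le C(1+\K+\log n).
\]
For a sequence of models with $L$ fixed and $\K=o(n)$, we therefore have $\Delta=o(n)$ if and only if $M(t)\le e^{t+o(n)}$ uniformly in $t\ge0$.
\end{corollary}

The condition on $M$ can fail even for interactions as weak as those of the Curie--Weiss model.

\begin{proposition}\label{pr:counter}
Let $\lambda$ be uniform on $\{-1,1\}^n$. For all large $n$ there is a potential satisfying \emph{(A)} with $L=128$, such that $a_{ij}\le128/n$ for all $i,j$ and $\Delta\ge n/1000-2$.
\end{proposition}

\subsection{Unbounded potentials}\label{se:unbounded}

There is a parallel theory for potentials with Lipschitz gradient, the class considered in \cite{Lacker}. In this subsection $E=\R^n$ and $\lambda$ is Lebesgue measure. The Hessian now only needs to be small on average, as measured by
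\[
\K':=\sum_{i\ne j}\int(\partial_{ij}f)^2\,d\rho_*.
\]
Let $\Sol'_r$ be the set of product measures $\mu$ which satisfy $\mathrm{LSI}(L)$ and $I(\mu\,|\,\rho_*)\le r$. The independent projection dissipates entropy at a rate of at most $I(\mu\,|\,\rho_*)$, so these measures are approximately stationary for it.

\begin{theorem}\label{th:euclid}
Suppose $f\in C^2(\R^n)$ has $L$-Lipschitz gradient, $\rho_*$ has a finite second moment, and each one-dimensional conditional law $\mu^i_{\bm{x}}$ satisfies $\mathrm{LSI}(L)$. Then
\[
\W_2^2(\rho_*,\pi)+\int I(\mu_{\bm{x}}\,|\,\rho_*)\,\rho_*(d\bm{x})\le C\K'.
\]
Moreover, the conclusions of Theorem \ref{th:sum} hold with $(\K',\Sol'_r,\W_2)$ in place of $(\K,\Sol_r,\dd)$.
\end{theorem}

If $f$ is strongly concave, then $\rho_*$ itself satisfies a log-Sobolev inequality and $\Sol'_r$ has diameter $O(\sqrt r)$. A single point is then a net, and \eqref{eq:count} gives $\Delta=O(1+\K')$, a bound of the type proved in \cite{LMY}. From this point of view, concavity serves to rule out multiple solutions.

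\subsection{Sharp error bounds}\label{se:sharp}

We return to assumption (A) and count the solutions in two classes of models. First consider pair interactions,
\begin{equation}\label{def:pair}
f(\bm{x})=\sum_{i<j}f_{ij}(x^i,x^j),
\end{equation}
with each $f_{ij}$ bounded and measurable. Let $\K_2$ be the sum over $i<j$ of the squared $L^2(\lambda^i\otimes\lambda^j)$-distance from $f_{ij}$ to the functions of the form $u(x^i)+v(x^j)$.

\begin{theorem}\label{th:pair}
If $f$ has the form \eqref{def:pair} and satisfies \emph{(A)}, then
\[
c\,\K_2\le\Delta\le C+C\K\log(2+n/\K).
\]
\end{theorem}

In Example \ref{ex:pair}, both $\K_2$ and $\K$ are of order $\tr(A^2)$. The mean field condition $\tr(A^2)=o(n)$ is therefore necessary as well as sufficient for $\Delta=o(n)$.

The logarithm cannot be removed. Split $n$ uniform spins in $\{-1,1\}$ into blocks of size $m$, and let $f_{ij}=x^ix^j/m$ within blocks and $f_{ij}=0$ otherwise. Then $\K$ is of order $n/m$, and $\sup\Phi=0$ because a spin with mean $u$ has relative entropy at least $u^2/2$. Each block is a critical Curie--Weiss model, whose partition function is of order $m^{1/4}$. Hence $\Delta=(n/m)(\frac14\log m+O(1))$.

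Next consider exponential random graphs \cite{CDi} and hypergraphs. Fix $k\ge2$, real numbers $\beta_1,\ldots,\beta_p$, and $k$-uniform hypergraphs $F_1,\ldots,F_p$ with $v_1,\ldots,v_p$ vertices. The $n=\binom Nk$ coordinates are indexed by the $k$-subsets of $\{1,\ldots,N\}$, the measure $\lambda$ is uniform on $\{0,1\}^n$, and
\begin{equation}\label{def:ERGM}
f(\bm{x})=\sum_{\ell=1}^p\beta_\ell N^{k-v_\ell}\sum_{\phi}\prod_{e\in F_\ell}x^{\phi(e)}.
\end{equation}
The inner sum is over injective maps from the vertices of $F_\ell$ to $\{1,\ldots,N\}$, and the product is over the edges of $F_\ell$.

\begin{theorem}\label{th:ERGM}
For the potential \eqref{def:ERGM} we have $\Delta\le CN^{k-1}\log N$, where $C$ depends only on $k$ and $(\beta_\ell,F_\ell)_{\ell\le p}$.
\end{theorem}

There is no restriction on the signs or sizes of the $\beta_\ell$. Counting all homomorphisms instead of injective ones changes $f$ by $O(N^{k-1})$ and leaves the bound intact. The power of $N$ is optimal. Indeed, if $p=1$, $\beta_1\ne0$, and $F_1$ consists of two edges sharing $k-1$ vertices, then Theorem \ref{th:pair} gives $\Delta\ge cN^{k-1}$.

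\subsection{Long-time behavior}\label{se:longtime}

Here $E_i=\R^d$, and $\rho_t$ is the time-$t$ law of the Langevin diffusion
\[
d\bm{Y}_t=\nabla\log\rho_*(\bm{Y}_t)\,dt+\sqrt2\,d\bm{B}_t,
\]
where $\log\rho_*$ refers to the Lebesgue density. For $i\ne j$, let $b_{ij}$ be the largest change in $\nabla_if$, in Euclidean norm, caused by changing coordinate $j$. Set $b_{ii}=0$.
\begin{enumerate}
\item[(B)] Assumption (A) holds, and each $\lambda^i$ satisfies $\mathrm{LSI}(L)$. The functions $f$ and $\log\rho_*$ are $C^2$, the drift $\nabla\log\rho_*$ is $L$-Lipschitz, and $(b_{ij})$ has operator norm at most $L$.
\end{enumerate}
This covers Example \ref{ex:pair} when $V\in C^2_b$ and $\log\lambda^i$ is a $C^2_b$ perturbation of a concave quadratic. Following \cite[Section 2.2]{Lacker}, the \emph{projected log-Sobolev inequality} with constant $\kappa>0$ is
\begin{equation}\label{def:PLSI}
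H(\mu\,|\,\rho_*)-\Delta\le\frac1{2\kappa}\widetilde I(\mu\,|\,\rho_*):=\frac1{2\kappa}\sum_{i=1}^n\E_\mu\Big|\E_\mu\Big[\nabla_i\log\frac{d\mu}{d\rho_*}(\bm{X})\,\Big|\,X^i\Big]\Big|^2,\quad\forall\mu\in\P^{\otimes n}.
\end{equation}
It involves only product measures, and it yields exponential convergence of the independent projection.

\begin{theorem}\label{th:dynamics}
Assume \emph{(B)} and $H(\rho_0\,|\,\rho_*)<\infty$.
\begin{enumerate}
\item We have $\int_0^\infty\D(\rho_t)\,dt\le CH(\rho_0\,|\,\rho_*)$. Thus the error in Theorem \ref{th:decomposition} for $\nu=\rho_t$, averaged over $t\in[0,T]$, is at most $C(\K+H(\rho_0\,|\,\rho_*)/T)$.
\item Suppose that \eqref{def:PLSI} holds and that \eqref{def:gap} has a unique optimizer $\mu_*$. Then, with constants depending only on $(L,\kappa)$,
\begin{align}
H(\mu_*\,|\,\rho_*)+H(\rho_*\,|\,\mu_*)&\le C\K,\label{eq:dyn1}\\
H(\nu\,|\,\rho_*)&\le C\big(I(\nu\,|\,\rho_*)+\K\big)\quad\text{for all }\nu,\label{eq:dyn2}\\
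H(\rho_t\,|\,\mu_*)&\le C\big(e^{-ct}H(\rho_0\,|\,\rho_*)+\K\big)\quad\text{for all }t\ge1.\label{eq:dyn3}
\end{align}
\end{enumerate}
\end{theorem}

\subsection{Related work}

The closest earlier results are the decompositions of low-complexity Gibbs measures by Eldan \cite{Eldan18}, Eldan--Gross \cite{EG1}, and Austin \cite{Austin19}. Product measures built from the discrete gradient of $f$, like our $\mu_{\bm{x}}$, appear in \cite{CD,Austin19}, and the approximate mean field equations for the components appear in \cite{EG1}. These works do not cover the potential of Proposition \ref{pr:counter}, since low complexity would force $\Delta=o(n)$. Where both theories apply, the rates differ. For exponential random graphs, \cite{EG2} gives a Hamming distance to the mixture and an $\ell^1$ residual of order $n^{15/16}$, whereas Theorem \ref{th:decomposition} gives $\sqrt{n\K}=O(n^{3/4})$ for both.

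Austin \cite{Austin20} also decomposes any measure whose dual total correlation is $o(n)$. That quantity controls the entropy of the mixture, which $\J$ does not. Arnese and Lacker \cite{AL} prove approximate independence of typical low-dimensional marginals, under log-concavity or a variance inequality.

For Ising models with coupling matrix $A$, sufficiency of the mean field condition is due to Basak and Mukherjee \cite{BM}. The rate was improved in \cite{JKR,Eldan20,Augeri}, reaching $\Delta\le C\sqrt{n\tr(A^2)}$ with a universal constant. Theorem \ref{th:pair} improves this order under (A). Its proof splits the interaction into a low-rank part and a contractive part, as is done for Ising models in \cite{KLR}. For exponential random graphs, the best general bound we know is $\Delta=O(N^{3/2})$, from combining \cite{Augeri} with the Gaussian width estimate of \cite{Eldan18}. Our constants grow exponentially with $L$, so we obtain nothing comparable for sparse graphs, which are a main concern of that literature.

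Summing over solutions of self-consistency equations is an old heuristic in spin glass theory \cite{DY}, and the enumeration of cores in \cite{HMS} plays a similar role for upper tails. Measures with small dissipation are studied as locally stationary distributions in \cite{LMRRW}. For exchangeable systems, the relation between nonlinear and $n$-particle log-Sobolev inequalities is the subject of \cite{DGPS,BBD,Monmarche}, and \cite{BBD} also treats random graphs. Those works seek inequalities without a defect. Our \eqref{eq:dyn2} has the defect $\K$, but it needs neither symmetry nor a special form of $f$.

\subsection{Outline of the rest of the paper}

Section \ref{se:sweep} contains the estimate on sequential resampling and proves Theorem \ref{th:general}. The decomposition and the sum formula are proved in Section \ref{se:proof:main} under (A), and in Section \ref{se:proof:euclid} for unbounded potentials. Section \ref{se:proof:counting} treats the examples, and Section \ref{se:proof:dynamics} the Langevin diffusion.

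\section{Preliminaries: One sweep of the Gibbs sampler}\label{se:sweep}

Let $\nu\ll\lambda$ be a probability measure. The \emph{$\nu$-sweep} is the chain $\bm{X}_0,\ldots,\bm{X}_n$ in which $\bm{X}_0\sim\nu$, and $\bm{X}_i$ is obtained from $\bm{X}_{i-1}$ by resampling coordinate $i$ from $\nu_i(\cdot\,|\,\bm{X}_{i-1})$. Every $\bm{X}_i$ has law $\nu$. For a separable Hilbert space $\mathsf H$, the transition operator of step $j$ is the orthogonal projection $P_jg=\E_\nu[g(\bm{X})\,|\,\bm{X}^{-j}]$ on $L^2(\nu;\mathsf H)$.

The next lemma is a probabilistic reading of the Hilbert space inequality behind Gao's quantum union bound \cite{Gao,OV}. Products of projections have also been used to compare scan orders for the Gibbs sampler \cite{GM}. We include the short proof.

\begin{lemma}\label{le:sweep}
For $g\in L^2(\nu;\mathsf H)$ and $0\le k\le l\le n$,
\[
\E\|g(\bm{X}_l)-g(\bm{X}_k)\|_{\mathsf H}^2\le4\sum_{j=k+1}^l\|g-P_jg\|^2_{L^2(\nu;\mathsf H)}.
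\]
\end{lemma}

\begin{proof}
Norms and inner products in this proof are those of $L^2(\nu;\mathsf H)$, and sums run over $k<j\le l$. Let $g_k=g$ and $g_j=P_jg_{j-1}$. Set
\[
S=\sum_j\|g-P_jg\|^2,\qquad T=\sum_j\|g_{j-1}-g_j\|^2,\qquad U=\langle g,g-g_l\rangle.
\]
By stationarity and self-adjointness, the left-hand side in the lemma equals $2U$. Since $g_{j-1}-g_j$ is orthogonal to the range of $P_j$,
\[
U=\sum_j\langle g-P_jg,\,g_{j-1}-g_j\rangle\le\sqrt{ST}.
\]
The Pythagorean theorem gives $T=\|g\|^2-\|g_l\|^2=2U-\|g-g_l\|^2\le2U$. Therefore $U\le2S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
We use the standard inequalities $\TV(p,q)^2\le\|\sqrt p-\sqrt q\|^2\le H(p\,|\,q)$. Take $\nu=\rho_*$ and $g^i(\bm{x})=(\mu^i_{\bm{x}})^{1/2}\in L^2(\lambda^i)$. This function does not depend on $x^i$, so $P_ig^i=g^i$. For $j\ne i$, let $q^{ij}_{\bm{x}}$ be the conditional law of coordinate $i$ given the coordinates other than $i$ and $j$. It does not depend on $x^j$, and $P_j$ projects onto such functions. Hence
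\[
\|g^i-P_jg^i\|^2_{L^2(\rho_*)}\le\int\Big\|\sqrt{\mu^i_{\bm{x}}}-\sqrt{q^{ij}_{\bm{x}}}\Big\|^2\rho_*(d\bm{x})\le\int H(\mu^i_{\bm{x}}\,|\,q^{ij}_{\bm{x}})\,\rho_*(d\bm{x})=\J_{ij}.
\]

We construct $\bm{Y}$ along with the sweep, by a sequential coupling in the style of Marton \cite{Marton}. At step $i$, given the past, draw $(X^i_i,Y^i)$ from a maximal coupling of $\mu^i_{\bm{X}_{i-1}}$ and $\mu^i_{\bm{X}_0}$. Set $\bm{X}=\bm{X}_0$ and $\bm{X}'=\bm{X}_n$. These vectors have the required laws, and Lemma \ref{le:sweep} gives
\[
\PP(X'^i\ne Y^i)^2\le\E\|g^i(\bm{X}_{i-1})-g^i(\bm{X}_0)\|^2\le4\sum_{j<i}\J_{ij},\qquad
\E\|g^i(\bm{X}_n)-g^i(\bm{X}_0)\|^2\le4\sum_{j\ne i}\J_{ij}.
\]
Sum over $i$.
\end{proof}

\section{Proof of the decomposition and the sum formula}\label{se:proof:main}

Assumption (A) is in force throughout this section.

\subsection{Local fields}

The local field at site $i$ is the function
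\[
\xi_i(\bm{x}):=f(\cdot,\bm{x}^{-i})-\int f(y,\bm{x}^{-i})\,\lambda^i(dy)\ \in L^2(\lambda^i).
\]
For $\mu\in\P^{\otimes n}$, set $\xi_i(\mu)=\int\xi_i\,d\mu$. This function has mean zero and oscillation at most $L$, and it does not depend on $\mu^i$. We have $\Gamma^i\mu\propto e^{\xi_i(\mu)}$ and $\mu_{\bm{x}}=\Gamma\delta_{\bm{x}}$. We view $\xi=(\xi_1,\ldots,\xi_n)$, as well as each element of $\M$, as a vector in the Hilbert space $\mathbb H=\bigoplus_iL^2(\lambda^i)$.

Changing $x^j$ changes $\xi_i(\bm{x})$ by at most $a_{ij}$ in supremum norm. By coupling, any two product measures therefore satisfy
\begin{equation}\label{eq:xiLip}
\|\xi_i(\mu)-\xi_i(\mu')\|\le\sum_ja_{ij}\TV(\mu^j,\mu'^j).
\end{equation}
In particular, $\xi:\M\to\mathbb H$ is $L$-Lipschitz.

For densities $q,q'$ with values in $[e^{-L},e^L]$, the quantities $\|q-q'\|^2$ and $\Var_{\lambda^i}(\log q-\log q')$ are comparable, because the exponential is bi-Lipschitz on bounded intervals. Hence
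\begin{equation}\label{eq:GammaLip}
\|\Gamma^i\mu-\Gamma^i\mu'\|\le C\|\xi_i(\mu)-\xi_i(\mu')\|.
\end{equation}
We will often use the Gibbs inequality $\int h\,dp\le H(p\,|\,q)+\log\int e^h\,dq$. Take $h=\log(q/q')$, with $q,q'$ as above, and note that $\int(q/q')\,dq\le1+e^L\|q-q'\|^2$. This gives, for any probability measures $p$ and $\nu$ and any $\mu,\mu'\in\M$,
\begin{equation}\label{eq:triangle}
H(p\,|\,q')\le2H(p\,|\,q)+C\|q-q'\|^2,\qquad H(\nu\,|\,\mu')\le2H(\nu\,|\,\mu)+C\dd(\mu,\mu')^2.
\end{equation}

In the next two lemmas, $\mu\in\M$ and $\bm{W}\sim\nu$ with $H(\nu\,|\,\mu)<\infty$. Let $p_j$ be the conditional law of $W^j$ given $W^1,\ldots,W^{j-1}$, and define the random product measures
\[
\eta_k=\delta_{W^1}\otimes\cdots\otimes\delta_{W^k}\otimes\mu^{k+1}\otimes\cdots\otimes\mu^n,\qquad0\le k\le n.
\]
The chain rule states that $\sum_j\E H(p_j\,|\,\mu^j)=H(\nu\,|\,\mu)$.

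\begin{lemma}\label{le:fields}
For any $k_1,\ldots,k_n\in\{0,\ldots,n\}$,
\[
\sum_{i=1}^n\E\|\xi_i(\eta_{k_i})-\xi_i(\mu)\|^2\le2\K+L^2H(\nu\,|\,\mu).
\]
In particular, the same bound holds for $\E\|\xi(\bm{W})-\xi(\mu)\|_{\mathbb H}^2$.
\end{lemma}

\begin{proof}
Write $\xi_i(\eta_{k_i})-\xi_i(\mu)=\sum_{j\le k_i}D_{ij}$, where $D_{ij}=\xi_i(\eta_j)-\xi_i(\eta_{j-1})$. Let $\overline D_{ij}$ be the conditional mean of $D_{ij}$ given $W^1,\ldots,W^{j-1}$, and let $\tau_j=\TV(p_j,\mu^j)$. By \eqref{eq:xiLip}, we have $\|D_{ij}\|\le a_{ij}$ and $\|\overline D_{ij}\|\le a_{ij}\tau_j$. For fixed $i$, the variables $D_{ij}-\overline D_{ij}$ are martingale differences. The sum in the lemma is thus at most
\[
2\sum_{i,j}a_{ij}^2+2\E\sum_i\Big(\sum_ja_{ij}\tau_j\Big)^2\le2\K+2L^2\,\E\sum_j\tau_j^2.
\]
Pinsker's inequality and the chain rule give $2\E\sum_j\tau_j^2\le H(\nu\,|\,\mu)$.
\end{proof}

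The following lemma says that $H(\cdot\,|\,\rho_*)$ varies only to second order near an approximate solution, even in directions which leave the set of product measures. It is the reason that our errors are linear in $\K$.

\begin{lemma}\label{le:compare}
We have $|H(\nu\,|\,\rho_*)-H(\mu\,|\,\rho_*)|\le C\big(H(\nu\,|\,\mu)+\Res(\mu)+\K\big)$.
\end{lemma}

\begin{proof}
Let $G(\bm{x})=f(\bm{x})-\sum_i\log\mu^i(x^i)$, so that
\[
H(\nu\,|\,\rho_*)-H(\mu\,|\,\rho_*)=H(\nu\,|\,\mu)-\int G\,d(\nu-\mu).
\]
Telescoping along $\eta_0,\ldots,\eta_n$ gives
\[
\int G\,d(\nu-\mu)=\sum_{i=1}^n\E\int h_i\,d(p_i-\mu^i),\qquad h_i:=\xi_i(\eta_{i-1})-\log\mu^i.
\]
Apply the Gibbs inequality to $\pm(h_i-\int h_i\,d\mu^i)$. Since $|h_i|\le2L$ and $\mu^i\le e^L$, we get
\[
\Big|\int h_i\,d(p_i-\mu^i)\Big|\le H(p_i\,|\,\mu^i)+C\,\Var_{\lambda^i}(h_i).
\]
Up to an additive constant, $h_i$ is the sum of $\xi_i(\eta_{i-1})-\xi_i(\mu)$ and $\log\Gamma^i\mu-\log\mu^i$. Therefore
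\[
\Var_{\lambda^i}(h_i)\le2\|\xi_i(\eta_{i-1})-\xi_i(\mu)\|^2+C\|\Gamma^i\mu-\mu^i\|^2.
\]
Sum over $i$, and use the chain rule and Lemma \ref{le:fields} with $k_i=i-1$.
\end{proof}

\subsection{Proof of Theorem \ref{th:decomposition}}

Run the $\nu$-sweep, and let $\nu_{\bm{x}}$ be the law of $\bm{X}_n$ given $\bm{X}_0=\bm{x}$. Then $\nu=\int\nu_{\bm{x}}\,\nu(d\bm{x})$. Whatever $\nu$ is, we have $\|\xi_i-P_j\xi_i\|\le a_{ij}$ almost everywhere. Lemma \ref{le:sweep} thus yields
\begin{equation}\label{eq:sweepfields}
\E\|\xi_i(\bm{X}_l)-\xi_i(\bm{X}_0)\|^2\le4\sum_ja_{ij}^2,\qquad0\le l\le n.
\end{equation}
Given $\bm{X}_0$ and the first $i-1$ coordinates of $\bm{X}_n$, the $i$th coordinate of $\bm{X}_n$ has law $\nu_i(\cdot\,|\,\bm{X}_{i-1})$. By the chain rule and \eqref{eq:triangle},
\begin{align*}
\E H(\nu_{\bm{X}_0}\,|\,\mu_{\bm{X}_0})&=\sum_i\E H\big(\nu_i(\cdot\,|\,\bm{X}_{i-1})\,\big|\,\mu^i_{\bm{X}_0}\big)\\
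&\le2\sum_i\E H\big(\nu_i(\cdot\,|\,\bm{X}_{i-1})\,\big|\,\mu^i_{\bm{X}_{i-1}}\big)+C\sum_i\E\|\mu^i_{\bm{X}_{i-1}}-\mu^i_{\bm{X}_0}\|^2\\
&\le2\D(\nu)+C\K.
\end{align*}
The last step used $\bm{X}_{i-1}\sim\nu$, \eqref{eq:GammaLip}, and \eqref{eq:sweepfields}.

For the residual, recall that $\mu_{\bm{x}}=\Gamma\delta_{\bm{x}}$. By \eqref{eq:GammaLip},
\[
\E\Res(\mu_{\bm{X}_0})\le C\,\E\|\xi(\bm{X}_0)-\xi(\bm{X}_n)\|_{\mathbb H}^2+C\,\E\|\xi(\bm{X}_n)-\xi(\mu_{\bm{X}_0})\|_{\mathbb H}^2.
\]
The first expectation is at most $4\K$ by \eqref{eq:sweepfields}. The second is at most $2\K+L^2\E H(\nu_{\bm{X}_0}\,|\,\mu_{\bm{X}_0})$, by Lemma \ref{le:fields} applied conditionally on $\bm{X}_0$. This proves the main estimate. The bound on $H(\rho_*\,|\,\pi)$ follows from it by joint convexity of entropy. \hfill\qedsymbol

\subsection{Proof of Theorem \ref{th:sum}}

We start with (1). Let $(\nu_{\bm{x}})$ be the kernel of Theorem \ref{th:decomposition} for $\nu=\rho_*$. If $C_0$ is large enough, Markov's inequality shows that
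\[
B:=\{\bm{x}:H(\nu_{\bm{x}}\,|\,\mu_{\bm{x}})+\Res(\mu_{\bm{x}})\le r\}
\]
satisfies $\rho_*(B)\ge1/2$. For $\bm{x}\in B$ we have $\mu_{\bm{x}}\in\Sol_r$. We may therefore partition $B$ into measurable sets $(B_\mu)_{\mu\in\NN}$ such that $\dd(\mu_{\bm{x}},\mu)\le\delta$ on $B_\mu$. Whenever $w_\mu:=\rho_*(B_\mu)$ is positive, define
\[
\overline\nu_\mu:=\frac1{w_\mu}\int_{B_\mu}\nu_{\bm{x}}\,\rho_*(d\bm{x}).
\]
Convexity and \eqref{eq:triangle} give $H(\overline\nu_\mu\,|\,\mu)\le2r+C\delta^2$. We also have $w_\mu\overline\nu_\mu\le\rho_*$, and so $H(\overline\nu_\mu\,|\,\rho_*)\le\log(1/w_\mu)$. Lemma \ref{le:compare} now implies
\begin{equation}\label{eq:weights}
H(\mu\,|\,\rho_*)\le\log(1/w_\mu)+C(r+\delta^2).
\end{equation}
Consequently,
\[
\frac1Z\sum_{\mu\in\NN}e^{\Phi(\mu)}=\sum_{\mu\in\NN}e^{-H(\mu\,|\,\rho_*)}\ge e^{-C(r+\delta^2)}\sum_{\mu\in\NN}w_\mu\ge\frac12e^{-C(r+\delta^2)}.
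\]
As $r\ge1$, this proves (1).

For (2), we show that an approximate solution can be identified from a single sample. Let $\mu\in\Sol_r$. By \eqref{eq:GammaLip}, and Lemma \ref{le:fields} with $\nu=\mu$,
\[
\int\dd(\mu_{\bm{y}},\mu)^2\,\mu(d\bm{y})\le2\Res(\mu)+C\int\|\xi(\bm{y})-\xi(\mu)\|_{\mathbb H}^2\,\mu(d\bm{y})\le2r+C\K\le C_1r,
\]
where $C_1$ does not depend on the choice of $C_0\ge1$. The set $A_\mu:=\{\bm{y}:\dd(\mu_{\bm{y}},\mu)^2\le2C_1r\}$ thus has $\mu(A_\mu)\ge1/2$. The conditioned measure $\nu=\mu(\cdot\,|\,A_\mu)$ satisfies $H(\nu\,|\,\mu)\le\log2$. Since it is carried by $A_\mu$, it also satisfies $H(\nu\,|\,\rho_*)\ge-\log\rho_*(A_\mu)$. By Lemma \ref{le:compare},
\begin{equation}\label{eq:mass}
e^{-H(\mu\,|\,\rho_*)}\le e^{Cr}\rho_*(A_\mu).
\end{equation}
If $C_0>2\sqrt{2C_1}$, the sets $(A_\mu)_{\mu\in\NN}$ are disjoint. Summing \eqref{eq:mass} over $\NN$ proves (2). \hfill\qedsymbol

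\subsection{Proof of Corollary \ref{co:criterion}}

Set $t_\mu=\sup\Phi-\Phi(\mu)$. By Theorem \ref{th:sum}, $\Delta$ is within $C(1+\K)$ of $\log\sum_{\mu\in\NN}e^{-t_\mu}$. For every $t$, the sum is at least $M(t)e^{-t}$. Next, $0\le t_\mu\le2Ln$, because $f$ has oscillation at most $Ln$ and $H(\mu\,|\,\lambda)\le Ln$ on $\M$. Grouping the terms by the value of $\lceil t_\mu\rceil$ bounds the sum by $e(2Ln+2)\sup_tM(t)e^{-t}$. \hfill\qedsymbol

\section{Proof of Theorem \ref{th:euclid} on unbounded potentials}\label{se:proof:euclid}

We use the following standard facts; see \cite{BGL} and \cite[Chapters 20 and 22]{Villani}. The property $\mathrm{LSI}(L)$ is preserved by products. If $q$ satisfies it, then $q$ has Gaussian tails, and
\[
\Var_q(g)\le L\int|\nabla g|^2\,dq,\qquad\W_2^2(p,q)\le L^2I(p\,|\,q)
\]
for all $g\in C^1$ and all probability measures $p$. Also, since $\nabla f$ is $L$-Lipschitz, the HWI inequality holds for all $\mu,\nu$ with finite second moments:
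\begin{equation}\label{eq:HWI}
H(\mu\,|\,\rho_*)\le H(\nu\,|\,\rho_*)+\W_2(\mu,\nu)\sqrt{I(\mu\,|\,\rho_*)}+\tfrac L2\W_2^2(\mu,\nu).
\end{equation}

\subsection{The decomposition}

Let $Q_i(u,\bm{x})$, for $u\in(0,1)$, be the quantile function of $\mu^i_{\bm{x}}$. We claim for $j\ne i$ that
\begin{equation}\label{eq:quantile}
\int_0^1|\partial_jQ_i(u,\bm{x})|^2\,du\le L^2\int\big(\partial_{ij}f(y,\bm{x}^{-i})\big)^2\,\mu^i_{\bm{x}}(dy).
\end{equation}
Let $p$ and $F$ be the density and distribution function of $\mu^i_{\bm{x}}$. Gaussian tails and the linear growth of $\nabla f$ allow us to differentiate in $x^j$ under the integral sign. By the implicit function theorem, $Q_i$ is $C^1$ and the left-hand side of \eqref{eq:quantile} equals $\int(\partial_jF)^2/p\,dy$. If $\varphi'\in C_c^\infty(\R)$, then
\[
\Big|\int\varphi'\,\partial_jF\,dy\Big|=|\Cov_p(\varphi,\partial_jf)|\le L\|\varphi'\|_{L^2(p)}\|\partial_{ij}f\|_{L^2(p)},
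\]
by the Poincar\'e inequality. Duality gives \eqref{eq:quantile}.

Define $S_i(u,\bm{x})=\partial_if(Q_i(u,\bm{x}),\bm{x}^{-i})$. Since $\partial_jS_i=\partial_{ij}f+\partial_{ii}f\,\partial_jQ_i$, the function $S_i$ also satisfies \eqref{eq:quantile}, with a larger constant. Let $g$ be any of $Q_i$, $S_i$, and $\partial_if$, where the first two are viewed as functions of $\bm{x}$ with values in $L^2(0,1)$. Each is square-integrable under $\rho_*$. The Poincar\'e inequality for $\mu^j_{\bm{x}}$ gives
\begin{equation}\label{eq:euclidP}
\|g-P_jg\|_{L^2(\rho_*)}^2\le C\int(\partial_{ij}f)^2\,d\rho_*,\qquad j\ne i.
\end{equation}

Realize the $\rho_*$-sweep by setting $X_i^i=Q_i(U_i,\bm{X}_{i-1})$, where $U_1,\ldots,U_n$ are independent uniform variables, independent of $\bm{X}_0$. Set $Y^i=Q_i(U_i,\bm{X}_0)$. Then $\bm{Y}$ has conditional law $\mu_{\bm{X}_0}$ given $\bm{X}_0$, and
\[
S_i(U_i,\bm{X}_0)=\partial_i\log\mu_{\bm{X}_0}(\bm{Y}),\qquad S_i(U_i,\bm{X}_{i-1})=\partial_if(\bm{X}_i).
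\]
Apply Lemma \ref{le:sweep} to $Q_i$ and $S_i$ between times $0$ and $i-1$, and to $\partial_if$ between times $i$ and $n$. Using \eqref{eq:euclidP} and the independence of $U_i$ from $(\bm{X}_0,\bm{X}_{i-1})$, we find
\[
\E|\bm{Y}-\bm{X}_n|^2+\sum_i\E|\partial_i\log\mu_{\bm{X}_0}(\bm{Y})-\partial_if(\bm{X}_i)|^2+\sum_i\E|\partial_if(\bm{X}_i)-\partial_if(\bm{X}_n)|^2\le C\K'.
\]
Let $\nu_{\bm{x}}$ be the law of $\bm{X}_n$ given $\bm{X}_0=\bm{x}$. Because $|\nabla f(\bm{X}_n)-\nabla f(\bm{Y})|\le L|\bm{X}_n-\bm{Y}|$, the triangle inequality yields
\begin{equation}\label{eq:eucliddecomp}
\int\big[\W_2^2(\nu_{\bm{x}},\mu_{\bm{x}})+I(\mu_{\bm{x}}\,|\,\rho_*)\big]\,\rho_*(d\bm{x})\le C\K'.
\end{equation}
The first claim of the theorem follows from convexity of $\W_2^2$.

\subsection{The sum formula}

For part (1), let $B$ be the set on which the integrand in \eqref{eq:eucliddecomp} is at most $r$. For $C_0$ large we have $\rho_*(B)\ge1/2$, and $\mu_{\bm{x}}\in\Sol'_r$ on $B$. Define $B_\mu$, $w_\mu$, and $\overline\nu_\mu$ as in the proof of Theorem \ref{th:sum}. By convexity, $\W_2^2(\overline\nu_\mu,\mu)\le2r+2\delta^2$. Then \eqref{eq:HWI} gives \eqref{eq:weights}, and we conclude as before.

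For part (2), let $\mu\in\Sol'_r$. Since $\mu$ is a product measure,
\[
\int\W_2^2(\mu,\mu_{\bm{y}})\,\mu(d\bm{y})\le L^2\sum_i\int I(\mu^i\,|\,\mu^i_{\bm{y}})\,\mu(d\bm{y})=L^2I(\mu\,|\,\rho_*)\le L^2r.
\]
Thus $A_\mu:=\{\bm{y}:\W_2^2(\mu,\mu_{\bm{y}})\le4L^2r\}$ has $\mu(A_\mu)\ge3/4$. By the Poincar\'e inequality for $\mu$, the function $\log(d\mu/d\rho_*)$ has variance at most $Lr$. It is therefore at most $H(\mu\,|\,\rho_*)+2\sqrt{Lr}$ with $\mu$-probability at least $3/4$. Intersecting the two events gives
\[
\rho_*(A_\mu)\ge\tfrac12\exp\big(-H(\mu\,|\,\rho_*)-2\sqrt{Lr}\big).
\]
This implies \eqref{eq:mass}, and the sets $(A_\mu)_{\mu\in\NN}$ are disjoint once $C_0>4L$. \hfill\qedsymbol

\section{Proofs for the error of the mean field approximation}\label{se:proof:counting}

We first note that \eqref{def:gap} has an optimizer under (A), and that every optimizer solves $\mu=\Gamma\mu$. As a function of $\mu^i$ alone, $H(\mu\,|\,\rho_*)$ equals $H(\mu^i\,|\,\Gamma^i\mu)$ plus a constant. This gives the second claim. Updating the factors one at a time, it also shows that the infimum may be restricted to $\M$. The set $\M$ is weakly compact in $\mathbb H$, and $\sum_iH(\mu^i\,|\,\lambda^i)$ is weakly lower semicontinuous. Finally, $\int f\,d\mu$ is weakly continuous on $\M$, as one sees by approximating $f$ in $L^2(\lambda)$ by finite sums of products.

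\subsection{Proof of Theorem \ref{th:pair}}

For $\mu\in\M$, let $f_{ij}^\mu$ be the function obtained by centering $f_{ij}$ in each variable under $\mu^i\otimes\mu^j$, and set $f^\mu_{ji}(z,y)=f^\mu_{ij}(y,z)$. This function is an average of mixed differences of $f$, so $|f_{ij}^\mu|\le a_{ij}$. Its norm in $L^2(\mu^i\otimes\mu^j)$ is the distance in that space from $f_{ij}$ to the functions $u(x^i)+v(x^j)$.

\emph{Upper bound.} Define a self-adjoint operator $T$ on $\mathbb H$ by
\[
(Tu)_i=\sum_{j\ne i}\int f^\lambda_{ij}(\cdot,z)u_j(z)\,\lambda^j(dz).
\]
Then $\xi(\mu)-\xi(\mu')=T(\mu-\mu')$. The operator norm of $T$ is at most $L$, and its squared Hilbert--Schmidt norm is at most $\K$. Let $\Pi$ be the spectral projection onto the eigenvalues of modulus greater than $\epsilon$. Its rank is at most $\K/\epsilon^2$. For $\mu,\mu'\in\Sol_r$, the bound \eqref{eq:GammaLip} gives
\[
\dd(\mu,\mu')\le2\sqrt r+C\|T(\mu-\mu')\|_{\mathbb H}\le2\sqrt r+CL\|\Pi(\mu-\mu')\|_{\mathbb H}+C\epsilon\,\dd(\mu,\mu').
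\]
Fix $\epsilon$ so that $C\epsilon=1/2$, and absorb the last term. Choose $\NN\subset\Sol_r$ which $\Pi$ maps bijectively onto a maximal $\sqrt r$-separated subset of $\Pi\Sol_r$. Then $\NN$ is a $C\sqrt r$-net. Since $\M$ lies in a ball of radius $e^L\sqrt n$, a comparison of volumes gives
\[
\log|\NN|\le C\K\log\big(1+C\sqrt{n/r}\big).
\]
Now apply \eqref{eq:count} with $r=C_0(1+\K)$.

\emph{Lower bound.} Let $\mu$ be an optimizer, and let $G=\sum_{i<j}f_{ij}^\mu$. The mean field equations show that $\log(d\rho_*/d\mu)-G$ is constant. Integrating against $\mu$ identifies the constant as $-\Delta$. As $H(\nu\,|\,\rho_*)\ge0$, every $\nu$ satisfies
\begin{equation}\label{eq:trial}
\Delta\ge\int G\,d\nu-H(\nu\,|\,\mu).
\end{equation}
Let $w_{ij}=\|f_{ij}^\mu\|^2_{L^2(\mu^i\otimes\mu^j)}$, so that $\sum_{i<j}w_{ij}\ge e^{-2L}\K_2$. Averaging over all subsets, we find $S\subset\{1,\ldots,n\}$ with
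\[
w:=\sum_{i\notin S}\sum_{j\in S}w_{ij}\ge\tfrac12e^{-2L}\K_2.
\]
Draw $Y^j\sim\mu^j$ independently for $j\in S$, and set $h_i=\sum_{j\in S}f_{ij}^\mu(\cdot,Y^j)$ for $i\notin S$. Up to a constant, $h_i$ is a difference of two local fields. It has mean zero under $\mu^i$, so $|h_i|\le2L$. By orthogonality, $\sum_{i\notin S}\E\|h_i\|^2_{L^2(\mu^i)}=w$.

Let $s=1/(2+2L)$. Given $(Y^j)_{j\in S}$, draw $Y^i\sim(1+sh_i)\mu^i$ independently for $i\notin S$, and let $\nu$ be the law of $\bm{Y}$. Bounding entropy by the chi-square divergence gives $H(\nu\,|\,\mu)\le s^2w$. In $\int G\,d\nu$, the pairs inside $S$ contribute zero, and the pairs with one index in $S$ contribute $sw$. The remaining pairs contribute at least
\[
-\frac{s^2}2\,\E\sum_{i,j\notin S}a_{ij}\|h_i\|_{L^2(\mu^i)}\|h_j\|_{L^2(\mu^j)}\ge-\frac{s^2L}2w.
\]
Thus \eqref{eq:trial} gives $\Delta\ge sw/2$. \hfill\qedsymbol

\subsection{Proof of Theorem \ref{th:ERGM}}

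In this proof, constants depend only on the parameters of the model. For distinct $k$-sets $e,e'$ we have $a_{ee'}\le CN^{|e\cap e'|-k}$. For fixed $e$, at most $CN^{k-j}$ sets $e'$ satisfy $|e\cap e'|=j$. Moreover, changing one coordinate changes $f$ by at most $C$. Hence (A) holds with $L$ independent of $N$, and $\K\le CN^{k-1}$.

Identify a product measure with its mean $m\in[0,1]^n$, and extend $f$ to $[0,1]^n$ by the multilinear formula \eqref{def:ERGM}. Then $\dd(m,m')=2|m-m'|$ and $\Gamma m=\sigma(\nabla f(m))$, where the logistic function $\sigma$ acts coordinatewise. Take $r=C_0(1+\K)$.

\emph{Step 1: An estimator for the gradient.} The derivative $\partial_ef(m)$ is a sum of boundedly many terms, one for each $\ell$, each edge $e_0\in F_\ell$, and each bijection from $e_0$ to $e$. Such a term equals $\beta_\ell$ times the average of
\[
1_{\{\phi\text{ injective}\}}\prod_{e'\in F_\ell,\ e'\ne e_0}m^{\phi(e')}
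\]
over independent uniform images of the $v_\ell-k$ remaining vertices. Let $w$ be a list of $\max_\ell v_\ell$ independent uniform vertices. Using its entries as these images defines a random map $\Psi^w$ with $\nabla f(m)=\E\Psi^w(m)$.

Every edge $e'\ne e_0$ contains a vertex outside $e_0$. Therefore $\Psi^w(m)$ depends only on the coordinates in the collection $E_w$ of $k$-sets which meet $w$, and
\begin{equation}\label{eq:Ew}
|E_w|\le CN^{k-1},\qquad\PP(e\in E_w)\le C/N\quad\text{for each }e.
\end{equation}
A difference of two products with factors in $[0,1]$ is at most the sum of the differences of the factors. If $e$ is also chosen uniformly, then $\phi$ is injective and $\phi(e')$ equals a given $k$-set with probability at most $C/n$. It follows that
\begin{equation}\label{eq:msLip}
\E|\Psi^w(m)-\Psi^w(m')|^2\le C|m-m'|^2,\qquad m,m'\in[0,1]^n.
\end{equation}
In particular, $\nabla f$ is $C$-Lipschitz on $[0,1]^n$.

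\emph{Step 2: Halving the radius.} We claim that there is a constant $C_2$ with the following property. For any $\widehat m\in[0,1]^n$ and $\epsilon\ge C_2\sqrt r$, the set $\{m\in\Sol_r:|m-\widehat m|\le\epsilon\}$ is covered by $\exp(CN^{k-1})$ Euclidean balls of radius $\epsilon/2$ with centers in $[0,1]^n$. The idea is to use $\widehat m$ as a control variate, as in variance-reduced stochastic gradient descent \cite{JZ}.

Let $m$ belong to this set. A small constant $\theta>0$ and a large integer $t$ will be fixed shortly. Round each coordinate of $m-\widehat m$ toward zero to a multiple of $\theta\epsilon/\sqrt n$. This produces
\[
\widetilde m=\widehat m+\frac{\theta\epsilon}{\sqrt n}z\in[0,1]^n,\qquad z\in\Z^n,\qquad|z|^2\le n/\theta^2,\qquad|\widetilde m-m|\le\theta\epsilon.
\]
With independent copies $w_1,\ldots,w_t$ of $w$, set
\[
g:=\nabla f(\widehat m)+\frac1t\sum_{s=1}^t\big(\Psi^{w_s}(\widetilde m)-\Psi^{w_s}(\widehat m)\big),\qquad R:=\bigcup_{s=1}^tE_{w_s}.
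\]
By \eqref{eq:msLip} and \eqref{eq:Ew},
\[
\E|g-\nabla f(\widetilde m)|^2\le\frac{C\epsilon^2}t,\qquad\E\sum_{e\in R}(z^e)^2\le\frac{Ct}{\theta^2}N^{k-1}.
\]
By Markov's inequality, for some realization both quantities are at most three times these bounds. For that realization,
\[
|m-\sigma(g)|\le|m-\sigma(\nabla f(m))|+|\nabla f(m)-g|\le\sqrt r+C\theta\epsilon+C\epsilon/\sqrt t.
\]
This is at most $\epsilon/2$ for suitable constants $\theta$, $t$, and $C_2$.

Given $\widehat m$ and $\epsilon$, the point $\sigma(g)$ is determined by $w_1,\ldots,w_t$ and $(z^e)_{e\in R}$. There are at most $N^C$ choices of the former. The latter is an integer vector whose dimension and squared norm are both at most $CN^{k-1}$. The number of $z\in\Z^s$ with $|z|^2\le q$ is at most $e^q\sum_{z\in\Z^s}e^{-|z|^2}\le e^{q+s}$. So there are at most $\exp(CN^{k-1})$ possible centers, which proves the claim.

\emph{Step 3: Iteration.} Start from one ball of radius $\sqrt n$, and apply Step 2 until the radius drops below $C_2\sqrt r$. This takes at most $C\log N$ rounds. Choosing a point of $\Sol_r$ in each ball which contains one, we obtain a $C\sqrt r$-net $\NN$ with $\log|\NN|\le CN^{k-1}\log N$. The theorem follows from \eqref{eq:count}. \hfill\qedsymbol

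\subsection{Proof of Proposition \ref{pr:counter}}

The example is an associative memory with exponentially many patterns, in the spirit of \cite{DHLUV}. For fixed $\bm{y}$, Hoeffding's inequality gives $\lambda(\bm{x}\cdot\bm{y}>n/4)\le e^{-n/32}$. For large $n$ we may thus greedily choose a set $\mathcal C\subset\{-1,1\}^n$ of size $\lceil e^{n/1000}\rceil$ with pairwise inner products at most $n/4$. Define
\[
f=\sum_{\bm{y}\in\mathcal C}f_{\bm{y}},\qquad f_{\bm{y}}(\bm{x})=16n\Big(\frac{\bm{x}\cdot\bm{y}}n-\frac34\Big)_+^2.
\]
For $m\in[-1,1]^n$ and distinct $\bm{y},\bm{y}'\in\mathcal C$, we have $m\cdot(\bm{y}+\bm{y}')\le n+\bm{y}\cdot\bm{y}'\le5n/4$. Hence
\begin{equation}\label{eq:oneword}
m\cdot\bm{y}>5n/8\quad\text{for at most one }\bm{y}\in\mathcal C.
\end{equation}
For $n>32$, it follows that at most one $f_{\bm{y}}$ fails to vanish identically on any given two-dimensional face of the cube. Therefore $a_{ij}\le128/n$, and changing one coordinate changes $f$ by at most $16$. This proves (A).

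The integral $Z_1=\int e^{f_{\bm{y}}}\,d\lambda$ does not depend on $\bm{y}$. As $f_{\bm{y}}(\bm{y})=n$, we have $Z_1\ge(e/2)^n\ge2$. The functions $f_{\bm{y}}$ have disjoint supports, so
\[
Z=1+|\mathcal C|(Z_1-1)\ge|\mathcal C|Z_1/2.
\]
Now let $\mu$ be any product measure, and apply \eqref{eq:oneword} to its mean. For every $\bm{y}\in\mathcal C$ except possibly one, say $\bm{y}_0$, Hoeffding's inequality gives $\int f_{\bm{y}}\,d\mu\le ne^{-n/128}$. For large $n$ we deduce
\[
\Phi(\mu)\le\int f_{\bm{y}_0}\,d\mu-H(\mu\,|\,\lambda)+1\le\log Z_1+1.
\]
Hence $\Delta\ge\log|\mathcal C|-2$. \hfill\qedsymbol

\section{Proof of Theorem \ref{th:dynamics} on long-time behavior}\label{se:proof:dynamics}

We use three standard facts \cite{BGL}. By the Holley--Stroock perturbation principle, each $\mu^i_{\bm{x}}$ satisfies $\mathrm{LSI}(Le^L)$. Applying this to each term in the definition of $\D$ gives
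\begin{equation}\label{eq:DI}
\D(\nu)\le CI(\nu\,|\,\rho_*).
\end{equation}
Because the drift is $L$-Lipschitz, the entropy dissipation identity and the Bakry--\'Emery estimate hold for $0\le s\le t$:
\begin{equation}\label{eq:BE}
H(\rho_t\,|\,\rho_*)+\int_s^tI(\rho_u\,|\,\rho_*)\,du=H(\rho_s\,|\,\rho_*),\qquad I(\rho_t\,|\,\rho_*)\le e^{2L(t-s)}I(\rho_s\,|\,\rho_*).
\end{equation}
Part (1) follows at once. For part (2), we allow constants to depend on $\kappa$, and we abbreviate $\mathcal F(\mu)=H(\mu\,|\,\rho_*)$.

\emph{Step 1: Approximate solutions are close to $\mu_*$.} We show that
\begin{equation}\label{eq:errorbound}
\dd(\mu,\mu_*)^2\le C\Res(\mu),\qquad\mu\in\M.
\end{equation}
For $s\in[0,1]$, let $\mu_s\in\M$ have factors $(1-s)\mu^i+s\Gamma^i\mu$. Then
\[
\frac d{ds}\mathcal F(\mu_s)=\sum_i\int\big(\log\mu_s^i-\xi_i(\mu_s)\big)\big(\Gamma^i\mu-\mu^i\big)\,d\lambda^i.
\]
At $s=0$, this equals $-\sum_i\int(\log\Gamma^i\mu-\log\mu^i)(\Gamma^i\mu-\mu^i)\,d\lambda^i$, which lies between $-C\Res(\mu)$ and $-c\Res(\mu)$. By \eqref{eq:xiLip}, the derivative is $C\Res(\mu)$-Lipschitz in $s$. So for some constant $s_0\in(0,1)$,
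\begin{equation}\label{eq:descent}
\mathcal F(\mu)\le\mathcal F(\Gamma\mu)+C\Res(\mu),\qquad\mathcal F(\mu_{s_0})\le\mathcal F(\mu)-c\Res(\mu).
\end{equation}
The definitions of $\widetilde I$ and $b_{ij}$ give, by the coupling used for \eqref{eq:xiLip},
\[
\widetilde I(\Gamma\mu\,|\,\rho_*)=\sum_i\int|\nabla\xi_i(\mu)-\nabla\xi_i(\Gamma\mu)|^2\,d\Gamma^i\mu\le\sum_i\Big(\sum_jb_{ij}\TV(\mu^j,\Gamma^j\mu)\Big)^2\le L^2\Res(\mu).
\]
Applying \eqref{def:PLSI} to $\Gamma\mu$ and using the first part of \eqref{eq:descent}, we obtain
\begin{equation}\label{eq:PL}
\mathcal F(\mu)-\Delta\le C\Res(\mu).
\end{equation}
Now iterate the map $\mu\mapsto\mu_{s_0}$. By \eqref{eq:descent} and \eqref{eq:PL}, each step multiplies $\mathcal F-\Delta$ by at most $1-c$. The length of a step is at most $\sqrt{\Res}\le C\sqrt{\mathcal F-\Delta}$, evaluated at its starting point. The iterates thus converge to an optimizer, which must be $\mu_*$, and they travel a total distance of at most $C\sqrt{\mathcal F(\mu)-\Delta}$. Together with \eqref{eq:PL}, this proves \eqref{eq:errorbound}.

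\emph{Step 2: From product measures to all measures.} Let $\nu\ll\lambda$. Combining convexity, \eqref{eq:triangle}, \eqref{eq:errorbound}, and Theorem \ref{th:decomposition} gives
\begin{equation}\label{eq:all}
H(\nu\,|\,\mu_*)\le\int\big[2H(\nu_{\bm{x}}\,|\,\mu_{\bm{x}})+C\Res(\mu_{\bm{x}})\big]\,\nu(d\bm{x})\le C\big(\D(\nu)+\K\big).
\end{equation}
In particular, $H(\rho_*\,|\,\mu_*)\le C\K$. Since $\Res(\mu_*)=0$, Lemma \ref{le:compare} with $\nu=\rho_*$ gives $H(\mu_*\,|\,\rho_*)\le C\K$, and this proves \eqref{eq:dyn1}. For general $\nu$, the same lemma together with \eqref{eq:all} and \eqref{eq:DI} proves \eqref{eq:dyn2}.

By \eqref{eq:dyn2}, \eqref{eq:BE}, and Gr\"onwall's inequality,
\[
H(\rho_t\,|\,\rho_*)\le e^{-ct}H(\rho_0\,|\,\rho_*)+C\K.
\]
For $t\ge1$, integrating the second part of \eqref{eq:BE} over $s\in[t-1,t]$ gives $I(\rho_t\,|\,\rho_*)\le e^{2L}H(\rho_{t-1}\,|\,\rho_*)$. Inserting these two bounds into \eqref{eq:all} and \eqref{eq:DI}, with $\nu=\rho_t$, proves \eqref{eq:dyn3}. \hfill\qedsymbol

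\end{document}
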